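\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\def\CM{{\mathbb C}} \def\ZM{{\mathbb Z}} \def\QM{{\mathbb Q}}
\def\FM{{\mathbb F}} \def\DM{{\mathbb D}}
\def\gg{{\mathfrak g}} \def\MG{{\mathfrak M}} \def\LG{{\mathfrak L}}
\def\PG{{\mathfrak P}}
\def\TC{{\mathcal T}} \def\JC{{\mathcal J}} \def\FC{{\mathcal F}}
\def\QC{{\mathcal Q}} \def\RC{{\mathcal R}} \def\NC{{\mathcal N}}
\def\OC{{\mathcal O}} \def\WC{{\mathcal W}} \def\LC{{\mathcal L}}
\def\ic{\mathbf{IC}} \def\uk{\underline{k}} \def\Gr{\mathrm{Gr}}
\def\l{\lambda} \def\g{\gamma} \def\e{\varepsilon} \def\p{{}^p}
\def\Wloc{W^{\mathrm{loc}}} \def\BM{\mathrm{BM}}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\End}{End}
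\DeclareMathOperator{\Ext}{Ext} \DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Perv}{Perv} \DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{im} \DeclareMathOperator{\coker}{coker}

\begin{document}

\title{A geometric Ringel dual of the Satake category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split simply connected group of type $A$, $D$ or $E$ over a
field $k$ of any characteristic. We show that perverse sheaves with
coefficients in $k$ on Nakajima's quiver varieties of the same type give
highest weight categories which are Ringel dual to categories of
representations of $G$. It follows that the symplectic duality between
quiver varieties and slices in the affine Grassmannian is a Ringel duality
on modular perverse sheaves. We deduce that the integral intersection
cohomology complexes of these quiver varieties have torsion-free stalks,
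and that their decomposition numbers are the Weyl multiplicities of tilting
modules. We also construct a geometric Schur functor for every tensor
product of minuscule representations.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{} In 1986, Donkin~\cite{Don86} attached generalized Schur
algebras to any split reductive group. Let $G$ be split, simple, simply
connected and simply laced over a field $k$. For a dominant weight $\l$,
let $\Pi(\l)$ be the set of dominant weights $\mu\le\l$. Let $C_k(\l)$ be
the category of finite-dimensional representations of $G$ whose dominant
weights lie in $\Pi(\l)$. It is the module category of a quasi-hereditary
algebra $S_k(\l)$. For $G=SL_n$ and $\l=d\varpi_1$ this is the classical
Schur algebra.

In the classical case with $n\ge d$, Mautner~\cite{Mau} identified
$C_k(\l)$ with the category of equivariant perverse sheaves on the
nilpotent cone $\NC_d\subset\mathfrak{gl}_d$. This category is its own
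Ringel dual, a theorem of Donkin~\cite{Don93} which Achar and
Mautner~\cite{AM} explained geometrically. Braden and Mautner~\cite{BM}
then proved that Gale dual unimodular hypertoric varieties carry Ringel
dual highest weight categories of perverse sheaves. In both situations the
two varieties are symplectic dual in the sense of~\cite{BLPW}, and this
raises the question of what happens for other dual pairs.

We answer it for the dual pairs formed by a quiver variety of finite type
and a slice in the affine Grassmannian. Perverse sheaves on the slices are
described by the geometric Satake equivalence~\cite{MV}. Our main theorem
is its counterpart for quiver varieties.

\subsection{} Write $\l=\sum_i w_i\varpi_i$, and let $X=X(\l)$ be
Nakajima's affine quiver variety with framing $(w_i)$, often denoted
$\MG_0(\infty,w)$. It is a complex variety with an action of
$H=\prod_i GL_{w_i}(\CM)$. Its symplectic leaves
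$j_\mu:X_\mu\hookrightarrow X$ are labeled by $\Pi(\l)$, and
$X_\nu\subset\overline{X_\mu}$ if and only if $\nu\ge\mu$. Put
$d_\mu=\dim X_\mu$ and
\[
\JC_!(\mu)=\p j_{\mu!}\uk[d_\mu],\qquad
\JC_*(\mu)=\p j_{\mu*}\uk[d_\mu],\qquad
\ic(\mu)=j_{\mu!*}\uk[d_\mu].
\]
For each weight $\g$ of the Weyl module $\Delta(\l)$ there is a smooth
quiver variety $\MG(\g)$, of dimension $d_\g$, with a projective map
$\pi_\g:\MG(\g)\to X$. For $\g$ dominant this is a symplectic resolution
of $\overline{X_\g}$. Consider the perverse sheaves
\[
\TC_\g=\pi_{\g*}\uk[d_\g],\qquad \TC=\bigoplus_\g\TC_\g .
\]
Let $P_H(X;k)$ be the category of $H$-equivariant perverse sheaves
constructible along the leaves. Let $P(X;k)$ be its full subcategory of
subquotients of the objects $\TC^{\oplus n}$. Finally, let $c$ be the
largest coefficient of the highest root. Thus $c=1,2,3,4,6$ in types $A$,
$D$, $E_6$, $E_7$, $E_8$.

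\begin{thm}\label{thm-main}
Let $k$ be any field and $\l$ any dominant weight.
\begin{enumerate}
\item $P(X;k)$ is a highest weight category for the closure order. Its
standard, costandard and simple objects are the $\JC_!(\mu)$,
$\JC_*(\mu)$ and $\ic(\mu)$, and $\TC$ is a full tilting object.
\item There is an isomorphism $S_k(\l)\cong\End(\TC)$, and $P(X;k)$ is
Ringel dual to $C_k(\l)$. The resulting equivalence
\[ D^b(C_k(\l))\stackrel{\sim}{\to}D^b(P(X;k)) \]
takes the Weyl module $\Delta(\mu)$ to $\JC_*(\mu)$, and the
indecomposable tilting module $T(\mu)$ to the injective hull of
$\ic(\mu)$.
\item If $w_i\ge c$ for all $i$, then $P(X;k)=P_H(X;k)$.
\end{enumerate}
\end{thm}

Every dominant weight lies below some $\l$ as in (3). Some condition on
$\l$ is necessary there (Remark~\ref{rmk-klein}).

Now let $\Gr$ be the affine Grassmannian of the complex dual group
$G^\vee$. For $\mu\in\Pi(\l)$, let $\WC^\l_\mu\subset\overline{\Gr^\l}$
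be the usual slice to the orbit $\Gr^\mu$. It is the symplectic dual of
$\overline{X_\mu}$. Let $P(\WC^\l_\mu;k)$ be the category of perverse
sheaves on the slice that are shifted restrictions of
$G^\vee(\OC)$-equivariant perverse sheaves on $\overline{\Gr^\l}$. Let
$P(\overline{X_\mu};k)$ consist of the objects of $P(X;k)$ supported on
$\overline{X_\mu}$.

\begin{thm}\label{thm-dual}
For every field $k$ and all dominant $\mu\le\l$, the categories
$P(\overline{X_\mu};k)$ and $P(\WC^\l_\mu;k)$ are Ringel dual highest
weight categories. The leaf $X_\nu$ corresponds to the leaf
$\WC^\l_\mu\cap\Gr^\nu$.
\end{thm}

Mirkovi\'c and Vilonen~\cite{MV} conjectured that the integral standard
sheaves on $\Gr$ have torsion-free stalks. This holds at good
primes~\cite{AR,MR} and can fail at bad ones~\cite{Ju08}. On the dual side
it holds at all primes. Let $\Wloc(\nu)$ be the graded local Weyl module
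of the current algebra $\gg[t]$ (see~\S\ref{sec-current}). Let
$K^m_{\nu\mu}$ be the multiplicity in its degree $m$ part of the simple
$\gg$-module of highest weight $\mu$.

\begin{thm}\label{thm-stalks}
With integer coefficients, $\JC_!(\mu;\ZM)\cong\ic(\mu;\ZM)$, and
$k\otimes^L\ic(\mu;\ZM)\cong\JC_!(\mu)$ for every field $k$. The stalk of
$\ic(\mu;\ZM)$ at a point of $X_\nu$ is free of rank $K^m_{\nu\mu}$ in
degree $-d_\nu-2m$, and vanishes in odd degrees.
\end{thm}

\begin{cor}\label{cor-tilt}
For $\mu,\nu\in\Pi(\l)$ and $x\in X_\nu$, we have
\[
[\JC_!(\mu):\ic(\nu)]=(T(\nu):\Delta(\mu)),\qquad
\ch\Wloc(\nu)=\sum_{\eta\in\Pi(\l)}\chi(\ic(\eta)_x)\,\ch T(\eta).
\]
\end{cor}

Thus the local Euler characteristics of modular $\ic$-sheaves on quiver
varieties and the characters of tilting modules determine each other.

\subsection{} The proof has two steps. The first concerns a single fiber
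of $\pi=\bigsqcup\pi_\g$. We show that its integral homology, in all
degrees, is the standard lattice in a level one affine Demazure module.
Canonical bases then give it a Weyl filtration over every field.

The second step uses the functor $M\mapsto M\otimes_{S_k(\l)}\TC$. The
costalks of its derived functor are controlled by Tor groups between $M$
and the homology of the fibers. By the first step the higher Tor groups
vanish when $M$ is a Weyl module. This forces $\Delta(\mu)$ to go to
$\JC_*(\mu)$, and the highest weight structure follows. Geometric Satake
is used only for Theorem~\ref{thm-dual}.

\subsection{} Theorem~\ref{thm-main} also identifies tilting modules with
exact functors on $P(X;k)$. When $\l$ is a sum of minuscule weights, we
show that their tensor product $E$ corresponds to hyperbolic localization.
We obtain a quotient functor from $P(X;k)$ to $\End_G(E)$-modules
(Theorem~\ref{thm-schur}). For $\NC_d$ it is the geometric Schur functor
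of~\cite{Mau}.

\subsection{Related work} The action of $\gg$ on the homology of quiver
varieties is due to Nakajima~\cite{Na98}, who also treats the integral
form. The isomorphism $S_k(\l)\cong\End(\TC)$ involves only top-degree
homology and is close to his results. What is new is the description of
the abelian category, for which we need the homology of the fibers in every
degree. Lemmas~\ref{lem-div} and~\ref{lem-gen} adapt arguments that
Nakajima gives in $K$-theory~\cite[\S12]{Na01}. Over $\CM$, the description
of the fibers and of the $\ic$ stalks by local Weyl modules is known
\cite{Na01,Var,KN}. The use of canonical bases to produce Weyl filtrations
comes from Lusztig~\cite[Ch.~27]{Lus}; see also~\cite{Kan}.

In type $A$, quiver varieties are themselves slices in nilpotent
cones~\cite{Maf}. There Theorems~\ref{thm-dual} and~\ref{thm-stalks} can
also be extracted from \cite{Mau,Don93,AR}. That route is not available in
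general in types $D$ and $E$. Neither is the method of~\cite{BM}, which
uses a torus action with isolated fixed points. The summands of $\TC$ are
parity complexes in the sense of~\cite{JMW}. For the same dual pairs,
symplectic duality has been established as a Koszul duality between
categories $\OC$ over $\CM$ in~\cite{KTWWY}; we do not use this.

\subsection{} Section~\ref{sec-cast} collects the results that we quote.
Section~\ref{sec-fibers} computes the integral homology of the fibers.
Theorem~\ref{thm-main} is proved in
Sections~\ref{sec-weyl}--\ref{sec-mono}, Theorem~\ref{thm-dual} in
Section~\ref{sec-dual}, and Theorem~\ref{thm-stalks} in
Section~\ref{sec-stalks}. Section~\ref{sec-schur} treats Schur functors.

\section{The cast}\label{sec-cast}

\subsection{Notation} Let $\gg$ be the complex Lie algebra of the same type
as $G$, with Dynkin diagram $I$, simple roots $\alpha_i$ and Chevalley
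generators $e_i,f_i,h_i$. We write $y^{(n)}=y^n/n!$. The Kostant form
$U_\ZM$ is generated by the $e_i^{(n)}$ and $f_i^{(n)}$. Sheaves are taken
in the classical topology, and $\DM$ is Verdier duality. We write
$\Perv(X)$ for the category of all perverse $k$-sheaves constructible along
the leaves, and $i_x$ for the inclusion of a point $x$.

\subsection{Generalized Schur algebras}\label{sec-gsa}
We refer to~\cite{Don86} and~\cite[Part~II, Chs.~4, A, E]{Jan}. Let
$S_\ZM(\l)$ be the image of $U_\ZM$ in the endomorphisms of the sum of the
simple $\gg$-modules with highest weights in $\Pi(\l)$. It contains the
weight idempotents $1_\g$, and $S=S_k(\l)$ is $k\otimes S_\ZM(\l)$. The
algebra $S$ is quasi-hereditary, with the Weyl modules as standard modules.
In particular it has finite global dimension. A direct summand of a module
with a Weyl filtration has a Weyl filtration.

The anti-involution exchanging $e_i$ and $f_i$ lets us view each object of
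$C_k(\l)$ as either a left or a right $S$-module. The orthogonality of Weyl
and dual Weyl modules then reads
\begin{equation}\label{eq-tor}
\Tor^S_a(\Delta(\mu),\Delta(\nu))=
\begin{cases}k&\text{if $a=0$ and $\mu=\nu$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

Let $\RC$ be the Ringel dual of $C_k(\l)$~\cite{Rin,Don93}. It is a highest
weight category for the opposite order on $\Pi(\l)$. We denote its
standard, costandard and simple objects by $\Delta'(\mu)$, $\nabla'(\mu)$
and $L'(\mu)$. There is an equivalence
\begin{equation}\label{eq-ringel}
D^b(C_k(\l))\cong D^b(\RC)
\end{equation}
which takes the projective cover $P(\mu)$ to the indecomposable tilting
object labeled by $\mu$, takes $\Delta(\mu)$ to $\nabla'(\mu)$, and takes
$T(\mu)$ to the injective hull of $L'(\mu)$. In $D^b(\RC)$, the object
$\Delta'(\mu)$ is characterized by
$R\!\Hom(\Delta'(\mu),\nabla'(\nu))=k^{\delta_{\mu\nu}}$ for all $\nu$.

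\subsection{Quiver varieties} Let $\g=\l-\sum v_i\alpha_i$, and fix complex
vector spaces $V_i$, $W_i$ of dimensions $v_i$, $w_i$. A \emph{datum}
consists of maps $V_i\to V_j$ for adjacent $i,j$ and maps
$V_i\rightleftarrows W_i$. With signs given by an orientation, they
assemble into
\[
V_i\xrightarrow{\ \sigma_i\ }W_i\oplus\bigoplus_{j\sim i}V_j
\xrightarrow{\ \tau_i\ }V_i ,
\]
and we require $\tau_i\sigma_i=0$. A datum is \emph{stable} if no nonzero
invariant graded subspace of $\bigoplus V_i$ maps to zero in
$\bigoplus W_i$. In that case each $\sigma_i$ is injective. The variety
$\MG(\g)=\MG(\g;\l)$ is the quotient of the space of stable data by
$\prod GL(V_i)$. The variety $X$ is the affine quotient of the space of all
data, for large $v_i$. The functions $\e_i=\dim\coker\tau_i$ on $\MG(\g)$
are upper semicontinuous. We use the following facts.

\begin{enumerate}
\item[(N1)] $\MG(\g)$ is nonempty exactly when $\g$ is a weight of
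$\Delta(\l)$. It is then smooth, connected and symplectic, of dimension
$d_\g=(\l,\l)-(\g,\g)$. The map $\pi_\g$ is projective and equivariant for
$H\times\CM^*$. The group $H$ preserves the symplectic form, and $\CM^*$
contracts $X$ to a point $0$. See \cite[\S\S3, 10]{Na98} and \cite{CB}.
\item[(N2)] The open set $\MG^\circ(\g)$ where all $\e_i$ vanish is
nonempty exactly when $\g\in\Pi(\l)$. Then $\pi_\g$ maps it isomorphically
onto $X_\g$. See \cite[\S\S3, 4, 10]{Na98} and \cite[\S2]{Na01}.
\item[(N3)] Near $x\in X_\nu$, the stratified space $X$ and each map
$\pi_\g$ are analytically isomorphic to the product of a ball with the
corresponding object for the framing $\nu$, near $0\in X(\nu)$. In
particular $\pi_\g^{-1}(x)$ is isomorphic to the central fiber
$\LG(\g;\nu)\subset\MG(\g;\nu)$. This is a projective variety, of dimension
$(d_\g-d_\nu)/2$ if nonempty. See \cite[Thm.~3.3.2]{Na01}.
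\item[(N4)] $H_*(\LG(\g;\nu);\ZM)$ is free, vanishes in odd degrees, and is
spanned by algebraic cycles. See \cite[\S7]{Na01}.
\end{enumerate}

By (N3), $\TC$ lies in $\Perv(X)$, and the functors attached to inclusions
of leaves preserve constructibility. For a constructible complex $\FC$ and
$x\in X_\nu$, we have $j_\nu^!\FC\in\p D^{\ge r}$ if and only if
$H^b(i_x^!\FC)=0$ for $b<d_\nu+r$.

\subsection{Hecke correspondences}\label{sec-hecke}
Let $Z$ be the disjoint union of the
$Z_{\g\g'}=\MG(\g)\times_X\MG(\g')$. By (N3),
$2\dim Z_{\g\g'}\le d_\g+d_{\g'}$. Hence
\[ A_\ZM=\bigoplus_{\g,\g'}H^{\BM}_{d_\g+d_{\g'}}(Z_{\g\g'};\ZM) \]
is a free abelian group, and it is a ring under convolution. For
$x\in X_\nu$ put $F_x(\g)=\pi_\g^{-1}(x)$ and
\[
N_x^m=\bigoplus_\g H_{d_\g-d_\nu-2m}(F_x(\g);\ZM),\qquad
N_x=\bigoplus_{m\ge0}N_x^m .
\]
The formalism of~\cite[\S8.6]{CG} is valid for any coefficients. Together
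with (N4), it gives
\begin{equation}\label{eq-conv}
\End(\TC)=k\otimes A_\ZM,\qquad H^{d_\nu+2m}(i_x^!\TC)=k\otimes N_x^m .
\end{equation}
The first of these acts on the second by convolution, and $i_x^!\TC$ has no
other cohomology. The self-duality $\DM\TC\cong\TC$ acts on $\End(\TC)$ by
transposing correspondences.

Let $\PG_i^{(n)}(\g)$ be the moduli space of stable data of weight $\g$
together with a subspace $V_i'\subset V_i$ of codimension $n$ containing
$\im\tau_i$. It carries the rank $n$ bundle $\QC=V_i/V_i'$. It has maps
\[
\MG(\g)\xleftarrow{\ p\ }\PG_i^{(n)}(\g)\xrightarrow{\ q\ }\MG(\g+n\alpha_i),
\]
where $q$ replaces $V_i$ by $V_i'$. The image of $p$ is $\{\e_i\ge n\}$.

\begin{enumerate}
\item[(N5)] $\PG_i^{(n)}(\g)$ is smooth, and $(p,q)$ embeds it as a closed
Lagrangian subvariety of the product, contained in $Z$. The open subset
$p^{-1}\{\e_i=n\}=q^{-1}\{\e_i=0\}$ is mapped isomorphically onto
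$\{\e_i=n\}$ by $p$. Via $q$, it is the Grassmann bundle of $n$-planes in
the vector bundle $\ker\tau_i/\im\sigma_i$ on $\{\e_i=0\}$, with
tautological bundle $\QC$. See \cite[\S\S5.3--5.4]{Na01}.
\end{enumerate}

The vector bundle in (N5) has rank $\langle h_i,\g\rangle+2n$. So the locus
$\{\e_i=n\}\subset\MG(\g)$ can be nonempty only if
$n\ge-\langle h_i,\g\rangle$. It is then smooth and irreducible, with
\begin{equation}\label{eq-codim}
\operatorname{codim}\{\e_i=n\}=n(n+\langle h_i,\g\rangle).
\end{equation}
In particular the generic value of $\e_i$ is
$\max(0,-\langle h_i,\g\rangle)$.

\subsection{The current algebra}\label{sec-current}
Write $\gg=\mathfrak n^-\oplus\mathfrak h\oplus\mathfrak n$. The local Weyl
module $\Wloc(\nu)$ is the universal finite-dimensional $\gg[t]$-module
generated by a vector of weight $\nu$ that is killed by $\mathfrak n[t]$
and $t\mathfrak h[t]$. It is graded by the degree in $t$. From the
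definition,
\begin{equation}\label{eq-K}
K^m_{\nu\mu}=0\ \text{ unless }\mu\le\nu,\qquad
K^0_{\nu\mu}=\delta_{\nu\mu},\qquad K^m_{\nu\nu}=\delta_{m0}.
\end{equation}

Let $\hat\gg$ be the untwisted affine algebra, with
$e_0=f_\theta\otimes t$ for $\theta$ the highest root. There is an
integrable highest weight module $V(\Lambda)$ of level one with an extremal
vector $u$ of $\mathfrak h$-weight $\nu$. We take $u$ in the canonical
basis. Then $D(\nu)=U(\gg[t])u$ is a Demazure module. It is generated under
the $e_j$, $j\in I\cup\{0\}$, by the extremal vector $\dot w_0u$. Here
$\dot w$ denotes a lift of an element $w$ of the finite Weyl group as a
product of operators $\exp(e_i)\exp(-f_i)\exp(e_i)$.

\begin{thm}\label{thm-known}
\begin{enumerate}
\item \textup{(Varagnolo~\cite{Var}, at $\hbar=0$; see~\cite[\S4]{KN}.)}
There is an algebra homomorphism $U(\gg[t])\to H_*^{\BM}(Z;\CM)$ with
\[
f_i\otimes t^r\mapsto\sum_\g\pm\,c_1(\QC)^r\cap[\PG_i^{(1)}(\g)],
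\]
where the signs depend only on $i$ and $\g$. It sends $e_i$ to a signed sum
of the transposes of the $[\PG_i^{(1)}(\g)]$. It sends $h_i$ to the sum of
the diagonals of the $\MG(\g)$ with coefficients $\langle h_i,\g\rangle$.
\item \textup{(Kodera--Naoi~\cite[\S4]{KN}.)}
$\bigoplus_\g H_*(\LG(\g;\nu);\CM)\cong\Wloc(\nu)$.
\item \textup{(Fourier--Littelmann~\cite{FL}.)}
$\Wloc(\nu)\cong D(\nu)$ as $\gg[t]$-modules.
\item \textup{(Kashiwara~\cite[\S3.2]{Kas}.)} The module $D(\nu)$ and its
quantum analogue are spanned by a subset of the canonical basis of
$V(\Lambda)$. The $\ZM$-span $D(\nu)_\ZM=D(\nu)\cap V(\Lambda)_\ZM$ of this
subset is generated by $\dot w_0u$ under the $e_j^{(n)}$,
$j\in I\cup\{0\}$.
\end{enumerate}
\end{thm}

\section{The integral homology of the fibers}\label{sec-fibers}

In this section we identify the lattice $N_x$. We begin with divided
powers. Let $\kappa=(r_1,\dots,r_n)$ be a sequence of nonnegative integers
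in which $r$ occurs $n_r$ times. Put
\[ f_{i,\kappa}=\prod_{r\ge0}(f_i\otimes t^r)^{(n_r)} . \]
Let $m_\kappa(\QC)$ be the monomial symmetric polynomial with exponents
$\kappa$ in the Chern roots of $\QC$.

\begin{lemma}\label{lem-div}
The image of $f_{i,\kappa}$ in $H_*^{\BM}(Z;\CM)$ is
$\sum_\g\pm\,m_\kappa(\QC)\cap[\PG_i^{(n)}(\g)]$. The image of $e_i^{(n)}$
is a signed sum of the transposes of the $[\PG_i^{(n)}(\g)]$.
\end{lemma}

\begin{proof}
Put $\MG^a=\MG(\g+a\alpha_i)$ and
$Y=\prod_{a=1}^n(\MG^{a-1}\times\MG^a)$, with the symplectic form reversed
on the second factor of each pair. Let $L\subset Y$ be the product of the
$n$ correspondences $\PG_i^{(1)}$; it is Lagrangian. Let $C\subset Y$ be
the coisotropic subvariety on which the two copies of $\MG^a$ agree for
$0<a<n$. The $n$-fold convolution is computed by intersecting $L$ with $C$
and pushing forward to $\MG^0\times\MG^n$.

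The scheme $L\cap C$ parametrizes a datum together with a chain of
subspaces of $V_i$, of codimensions $1,\dots,n$, containing $\im\tau_i$.
So it is the full flag bundle $b:\mathrm{Fl}(\QC)\to\PG_i^{(n)}(\g)$. It is
smooth, so the intersection is clean. The symplectic form identifies the
excess bundle $TY/(TL+TC)$ with the dual of $TL\cap TC^\perp$. The latter
consists of the tangent vectors to $L\cap C$ that vanish in
$\MG^0\times\MG^n$. Thus it is the relative tangent bundle $T_b$.

Let $y_1,\dots,y_n$ be the first Chern classes of the successive quotients
of the flag. By the excess intersection formula~\cite[\S6.3]{Ful}, the
relevant component of the image of $\prod_a(f_i\otimes t^{r_a})$ is
\[
\pm\,b_*\Bigl(c_{\rm top}(T_b)\prod_a y_a^{r_a}\cap[\mathrm{Fl}(\QC)]\Bigr)
=\pm\sum_{s\in\mathfrak S_n}\prod_a y_{s(a)}^{r_a}\cap[\PG_i^{(n)}(\g)].
\]
The sum over $\mathfrak S_n$ equals $(\prod_r n_r!)\,m_\kappa(\QC)$. This
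proves the first claim. The second is the transposed computation with all
$r_a=0$.
\end{proof}

It follows that $U_\ZM$ maps to $A_\ZM$. As a $\gg$-module under left
multiplication, $\CM\otimes A_\ZM$ has only weights of $\Delta(\l)$. So the
map factors through $S_\ZM(\l)$. By~\eqref{eq-conv} we obtain a
homomorphism
\begin{equation}\label{eq-action}
S\to\End(\TC),
\end{equation}
which takes $1_\g$ to the projection onto $\TC_\g$.

Fix $x\in X_\nu$. By Lemma~\ref{lem-div}, the lattice
$N_x\subset\CM\otimes N_x$ is preserved by $U_\ZM$ and by all the
$f_{i,\kappa}$. Each $N_x^m$ is preserved by $U_\ZM$, while
$f_i\otimes t^r$ raises $m$ by $r$. Let $u_x\in N_x^0$ be the class of the
point $F_x(\nu)$.

\begin{lemma}\label{lem-gen}
The group $N_x$ is generated by $u_x$ under the operators $f_{i,\kappa}$.
\end{lemma}

\begin{proof}
Let $N'$ be the subgroup so generated. By (N3) and (N4), it suffices to
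show that $N'$ contains the class of each irreducible closed subvariety of
each $F_x(\g)$. We use induction on the height of $\nu-\g$, and may assume
$\g\ne\nu$. By (N2), some $\e_i$ is positive at each point of $F_x(\g)$.
Hence every irreducible subvariety lies in $\{\e_i\ge1\}$ for some $i$.

Fix $i$. Let $F_{\ge n}$ and $F_n$ be the subsets of $F_x(\g)$ where
$\e_i\ge n$ and where $\e_i=n$. We show by descending induction on $n\ge1$
that the Chow group $CH_*(F_{\ge n})$ maps into $N'$. Put
$F'=F_x(\g+n\alpha_i)$, and let $F_0'\subset F'$ be the open set where
$\e_i=0$. By (N5) there is a Grassmann bundle $g:F_n\to F_0'$ with
tautological bundle $\QC$. Therefore $CH_*(F_n)$ is spanned by the classes
\[ m_\kappa(\QC)\cap g^*(z|_{F_0'}),\qquad z\in CH_*(F'), \]
by~\cite[\S14.6]{Ful}. Here we use that the $m_\kappa$ span the symmetric
polynomials over $\ZM$, and that cycles on $F_0'$ extend to $F'$.

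By (N5) again, the displayed class is the restriction to $F_n$ of
\[ p_*(m_\kappa(\QC)\cap q^!z)\in CH_*(F_{\ge n}), \]
where $q^!$ is the refined Gysin map. By Lemma~\ref{lem-div}, the homology
class of this cycle is $\pm f_{i,\kappa}[z]$. It lies in $N'$ by the
induction on $\g$. The exact sequence
\[ CH_*(F_{\ge n+1})\to CH_*(F_{\ge n})\to CH_*(F_n)\to0 \]
completes the induction on $n$.
\end{proof}

\begin{thm}\label{thm-fiber}
For $x\in X_\nu$ there is an isomorphism of $U_\ZM$-modules
$N_x\cong D(\nu)_\ZM$. For every field $k$ and every $m$, the module
$k\otimes N_x^m$ has a Weyl filtration in which $\Delta(\mu)$ occurs
$K^m_{\nu\mu}$ times. In particular $k\otimes N_x^0\cong\Delta(\nu)$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem-gen}, $u_x$ generates the $\gg[t]$-module
$\CM\otimes N_x$. It is killed by $\mathfrak n[t]$ for reasons of weight.
For $r>0$ it is killed by $h_i\otimes t^r=[e_i,f_i\otimes t^r]$, because
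the weight $\nu$ does not occur in $N_x^r$. So there is a graded surjection
$\Wloc(\nu)\to\CM\otimes N_x$. By (N3) and Theorem~\ref{thm-known}(2), both
sides have the same dimension. By Theorem~\ref{thm-known}(3), we may
therefore identify $\CM\otimes N_x$ with $D(\nu)$ so that $u_x=u$.

We compare the two lattices. The element $f_i\otimes t^r$ is a real root
vector of $\hat\gg$. Up to sign, it is conjugate to a Chevalley generator
under the group generated by the $\exp(e_j)\exp(-f_j)\exp(e_j)$,
$j\in I\cup\{0\}$. This group preserves $V(\Lambda)_\ZM$. Hence the
$f_{i,\kappa}$ preserve $D(\nu)_\ZM$, and Lemma~\ref{lem-gen} gives
$N_x\subset D(\nu)_\ZM$.

Conversely, $N_x$ is stable under $U_\ZM$, and so under each $\dot w$. It
is also stable under $(f_i\otimes t)^{(n)}$. As $\gg$ is simply laced,
$\theta$ is conjugate to $\alpha_i$. Thus $\pm e_0$ is conjugate to
$f_i\otimes t$ by some $\dot w$. It follows that $N_x$ contains $\dot w_0u$
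and is stable under $e_j^{(n)}$ for all $j\in I\cup\{0\}$.
Theorem~\ref{thm-known}(4) gives $D(\nu)_\ZM\subset N_x$.

The quantum analogue of $D(\nu)$ is a finite-dimensional
$U_q(\gg)$-module spanned by part of a canonical basis. It is therefore a
based module in the sense of~\cite[27.1.2]{Lus}. By
\cite[27.1.7--27.1.8]{Lus}, it has a filtration by based submodules whose
quotients are simple modules with their canonical bases. Taking integral
spans and setting $q=1$, we get a filtration of $D(\nu)_\ZM$ by integral
Weyl modules. Hence $k\otimes N_x$ has a Weyl filtration, and so does its
summand $k\otimes N_x^m$. The multiplicities are determined by the
character, which is that of the degree $m$ part of $\Wloc(\nu)$.
\end{proof}

\section{From Weyl modules to perverse sheaves}\label{sec-weyl}

View the objects of $C_k(\l)$ as right $S$-modules. Using
\eqref{eq-action}, define
\[ \Psi:C_k(\l)\to\Perv(X),\qquad \Psi(M)=M\otimes_S\TC. \]
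This is the left adjoint of $\Hom(\TC,-)$. It is right exact, and
$\Psi(1_\g S)=\TC_\g$.

\begin{prop}\label{prop-weyl}
The higher left derived functors of $\Psi$ vanish on modules with a Weyl
filtration. Moreover $\Psi(\Delta(\mu))\cong\JC_*(\mu)$. For $x\in X_\nu$
we have
\[ \dim H^{d_\nu+2m}(i_x^!\JC_*(\mu))=K^m_{\nu\mu}, \]
and this costalk vanishes in all other degrees.
\end{prop}

\begin{proof}
Let $M$ have a Weyl filtration, and choose a finite projective resolution
$P_\bullet\to M$. Apply the realization functor~\cite[\S3.1]{BBD} to the
complex of perverse sheaves $\Psi(P_\bullet)$. The result is a
constructible complex $\FC$ whose perverse cohomology is the cohomology of
$\Psi(P_\bullet)$. In particular $\FC\in\p D^{\le0}$.

The filtration of $P_\bullet$ by its terms gives a spectral sequence with
$E_1^{-a,b}=P_a\otimes_SH^b(i_x^!\TC)$, and hence with
\[
E_2^{-a,b}=\Tor_a^S(M,H^b(i_x^!\TC))\ \Longrightarrow\ H^{b-a}(i_x^!\FC).
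\]
By \eqref{eq-conv}, Theorem~\ref{thm-fiber} and \eqref{eq-tor}, the terms
with $a>0$ vanish. For $x\in X_\nu$, the only cohomology of $i_x^!\FC$ is
therefore
\[
H^{d_\nu+2m}(i_x^!\FC)=M\otimes_S(k\otimes N_x^m),\qquad m\ge0.
\]
So $\FC\in\p D^{\ge0}$. This proves the first claim and shows
$\FC=\Psi(M)$.

Now take $M=\Delta(\mu)$. The displayed group has dimension
$K^m_{\nu\mu}$. By~\eqref{eq-K}, $\FC$ is supported on $\overline{X_\mu}$,
and $j_\mu^*\FC$ is a shifted local system of rank one. The surjection
$1_\mu S\to\Delta(\mu)$ gives a surjection $\TC_\mu\to\FC$. Since
$\pi_\mu$ is an isomorphism over $X_\mu$, the local system is constant.

Let $i$ be the inclusion of $\overline{X_\mu}\setminus X_\mu$. We have
$K^0_{\nu\mu}=0$ for $\nu\ne\mu$, and there is no cohomology in odd
degrees. Hence $i^!\FC\in\p D^{\ge2}$. The triangle
$i_*i^!\FC\to\FC\to j_{\mu*}j_\mu^*\FC$ now gives $\FC\cong\JC_*(\mu)$.
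\end{proof}

\begin{prop}\label{prop-unit}
If $M$ has a Weyl filtration, then the unit $M\to\Hom(\TC,\Psi M)$ is an
isomorphism. In particular \eqref{eq-action} is an isomorphism, and $\Psi$
is fully faithful on modules with a Weyl filtration.
\end{prop}

\begin{proof}
First let $M=\Delta(\mu)$, and choose $x\in X_\mu$. Duality and adjunction
give
\[
\Hom(\TC,\JC_*(\mu))\cong\Hom(\JC_!(\mu),\TC)
\cong\Gamma(X_\mu,\mathcal H^{-d_\mu}j_\mu^!\TC).
\]
The last space embeds in the fiber $k\otimes N_x^0$ of this local system.
Under the embedding, the right action of a correspondence becomes the left
action of its transpose. By Lemma~\ref{lem-div}, transposition preserves
the image of $S$. So the image of the composite
\[ \Delta(\mu)\to\Hom(\TC,\JC_*(\mu))\hookrightarrow k\otimes N_x^0 \]
is an $S$-submodule. The highest weight vector goes to the surjection
$\TC_\mu\to\JC_*(\mu)$, and so to a nonzero vector of weight $\mu$. Since
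$k\otimes N_x^0\cong\Delta(\mu)$, the composite is surjective. By dimension
it is bijective, and hence so is the unit.

The general case follows by induction on the length of a Weyl filtration.
Indeed, by Proposition~\ref{prop-weyl}, $\Hom(\TC,\Psi(-))$ takes a short
exact sequence of modules with Weyl filtrations to a left exact sequence.
If the units of the outer terms are bijective, so is that of the middle
term. Taking $M=S$ shows that \eqref{eq-action} is bijective. Full
faithfulness follows by adjunction.
\end{proof}

\section{Equivalence of categories}\label{sec-equiv}

Compose the inverse of~\eqref{eq-ringel} with the left derived functor of
$\Psi$. We obtain a triangulated functor
\[ \Theta:D^b(\RC)\to D^b(\Perv(X)). \]
It takes a full tilting object of $\RC$ to $\TC$. By
Proposition~\ref{prop-weyl}, $\Theta\nabla'(\mu)\cong\JC_*(\mu)$.

\begin{lemma}\label{lem-std}
We have $\Theta\Delta'(\mu)\cong\JC_!(\mu)$.
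\end{lemma}

\begin{proof}
Let $P_\bullet\to\Delta(\mu)$ be a finite projective resolution. Then
$\DM\Psi(P_\bullet)$ is a coresolution of $\JC_!(\mu)$ by summands of sums
of copies of $\TC$. By Proposition~\ref{prop-unit}, it equals
$\Psi(Q^\bullet)$ for the complex of projective modules
$Q^\bullet=\Hom(\TC,\DM\Psi(P_\bullet))$. We must show that
\eqref{eq-ringel} takes $Q^\bullet$ to $\Delta'(\mu)$.

Transposition is an anti-involution $\iota$ of $S=\End(\TC)$ which fixes
each $1_\g$. By duality, $Q^\bullet$ is the complex of left modules
$\Hom_S(P_\bullet,S)$, made into right modules through $\iota$. So for any
right module $M$,
\[ \Hom_S(Q^\bullet,M)\cong P_\bullet\otimes_S{}^\iota M, \]
where ${}^\iota M$ is $M$ made into a left module through $\iota$.

The module ${}^\iota\Delta(\nu)$ has the character of $\Delta(\nu)$ and is
generated by its vector of weight $\nu$. By the universal property of Weyl
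modules it is isomorphic to $\Delta(\nu)$. Now~\eqref{eq-tor} gives
$R\!\Hom(Q^\bullet,\Delta(\nu))=k^{\delta_{\mu\nu}}$. Under
\eqref{eq-ringel}, this is the property which characterizes
$\Delta'(\mu)$.
\end{proof}

\begin{thm}\label{thm-equiv}
The functor $\Theta$ restricts to an exact equivalence
$\RC\stackrel{\sim}{\to}P(X;k)$, and $\Theta L'(\mu)\cong\ic(\mu)$.
\end{thm}

\begin{proof}
The functor $\Theta$ takes objects with a standard or a costandard
filtration into $\Perv(X)$. This applies to the projective and the
injective objects. Each $B\in\RC$ has a finite projective resolution and a
finite injective resolution. So $\Theta B$ lies both in degrees $\le0$ and
in degrees $\ge0$. Thus $\Theta$ restricts to an exact functor
$\RC\to\Perv(X)$.

By exactness $\Theta L'(\nu)\subset\JC_*(\nu)$, so it is supported on
$\overline{X_\nu}$. The kernel and cokernel of the canonical map
$\Delta'(\mu)\to\nabla'(\mu)$ have composition factors $L'(\nu)$ with
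$\nu>\mu$. Hence the induced map $\JC_!(\mu)\to\JC_*(\mu)$ is an
isomorphism over $X_\mu$. Its image $\Theta L'(\mu)$ is therefore
$\ic(\mu)$.

We next show that $\Hom(B,B')\to\Hom(\Theta B,\Theta B')$ is bijective. By
adjunction, $\Hom(\JC_!(\mu),\JC_*(\nu))=k^{\delta_{\mu\nu}}$. So the
previous paragraph settles the case $B=\Delta'(\mu)$, $B'=\nabla'(\nu)$.
Suppose that $B$ has a standard filtration and $B'$ a costandard one. On
such pairs the source is exact in each variable and the target is left
exact, so the claim follows by induction. In general, use a projective
presentation of $B$ and an injective copresentation of $B'$.

The essential image is closed under subobjects, and hence under quotients.
To see this, let $0\ne\FC\subset\Theta B$. A simple subobject of $\FC$ has
the form $\Theta L$ with $L$ simple. By full faithfulness, its inclusion
comes from an inclusion $L\subset B$. Now apply induction on the length to
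$\FC/\Theta L\subset\Theta(B/L)$.

The image contains $\TC$, so it contains $P(X;k)$. Conversely, every object
of $\RC$ is a quotient of a projective object, and every projective object
embeds in a tilting object. So the image is exactly $P(X;k)$.
\end{proof}

Parts (1) and (2) of Theorem~\ref{thm-main} follow from
Theorem~\ref{thm-equiv}, Proposition~\ref{prop-unit} and the properties of
\eqref{eq-ringel}. By Proposition~\ref{prop-weyl}, the derived equivalence
agrees with $\Psi$ on modules with a Weyl filtration.

\section{Monodromy on the leaves}\label{sec-mono}

In this section we prove Theorem~\ref{thm-main}(3). Call a leaf
\emph{equivariantly simply connected} if the Borel construction
$EH\times_HX_\mu$ is simply connected.

\begin{prop}\label{prop-full}
If every leaf is equivariantly simply connected, then $P(X;k)=P_H(X;k)$.
\end{prop}

\begin{proof}
The simple objects of $P_H(X;k)$ are then the $\ic(\mu)$. In this proof,
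$\Ext^1$ is taken in $P_H(X;k)$. As $j_{\mu!}$ is right $t$-exact, there is
an injection
\[
\Ext^1(\JC_!(\mu),\JC_*(\nu))\hookrightarrow
\Hom_{D_H(X_\mu)}(\uk[d_\mu],j_\mu^!\JC_*(\nu)[1]).
\]
For $\mu\ne\nu$ the target vanishes, because
$j_\mu^!\JC_*(\nu)\in\p D^{\ge2}$. For $\mu=\nu$ it is
$H^1_H(X_\mu;k)=0$.

Let $\mathcal P$ be a projective generator of $P(X;k)$, and let
$\mathcal I$ be the injective hull of $\ic(\nu)$ in $P(X;k)$. Their
standard and costandard filtrations show that
$\Ext^1(\mathcal P,\mathcal I)=0$. The map
$\Hom(\mathcal P,\mathcal I)\to\Hom(\mathcal P,\mathcal I/\ic(\nu))$ is
onto, so $\Ext^1(\mathcal P,\ic(\nu))=0$ for all $\nu$. Thus $\mathcal P$
is a projective generator of $P_H(X;k)$ as well. Since $P(X;k)$ is closed
under quotients, the two categories coincide.
\end{proof}

\begin{lemma}\label{lem-weight}
Suppose that $w_j\ge c$ for all $j$. For $\mu\in\Pi(\l)$ and $i\in I$, the
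weight $\mu-\varpi_i$ occurs in $\Delta(\l-\varpi_i)$.
\end{lemma}

\begin{proof}
Put $\l'=\l-\varpi_i$. Consider the weights $\g\le\l'$ whose pairing with
every positive coroot is at least $-c$. The weight $\mu-\varpi_i$ is one of
them. Let $\g=\l'-\sum v_l\alpha_l$ be such a weight, and suppose that
$\langle h_j,\g\rangle=-m<0$. Then $m\le c$, and
\[ 2v_j\ge\langle h_j,\l'-\g\rangle\ge(c-1)+m\ge2m-1 . \]
Hence $v_j\ge m$, and $s_j\g=\g+m\alpha_j\le\l'$. The condition on pairings
also holds for $s_j\g$, since $s_j$ permutes the positive coroots other
than $h_j$. Repeating this step, we find that the dominant conjugate of
$\mu-\varpi_i$ is at most $\l'$.
\end{proof}

\begin{prop}\label{prop-sc}
If $w_j\ge c$ for all $j$, then every leaf is equivariantly simply
connected.
\end{prop}

\begin{proof}
Identify $X_\mu$ with $\MG^\circ(\mu)$. The variety $\MG(\mu)$ has trivial
canonical bundle and resolves the normalization of $\overline{X_\mu}$. This
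normalization therefore has canonical singularities. It is contractible by
(N1). A resolution of log-terminal singularities induces an isomorphism on
$\pi_1$~\cite{Tak}, so $\MG(\mu)$ is simply connected.

By~\eqref{eq-codim}, the divisors in the complement of $\MG^\circ(\mu)$ are
the closures of the irreducible loci $D_i=\{\e_i=1\}$ with
$\langle h_i,\mu\rangle=0$. So $\pi_1(X_\mu)$ is normally generated by one
small loop around each such $D_i$. As $H$ is connected, the map
$\pi_1(X_\mu)\to\pi_1(EH\times_HX_\mu)$ is onto. It kills the orbits of
circles in $H$. It is therefore enough to realize each small loop as such
an orbit.

Fix $i$ with $\langle h_i,\mu\rangle=0$, and write $W_i=W_i'\oplus\CM$. Let
$\rho:\CM^*\to H$ scale the summand $\CM$ and fix $W_i'$ and the other
$W_j$. By Lemma~\ref{lem-weight} and (N1), the variety
$\MG(\mu-\varpi_i;\l-\varpi_i)$ is nonempty. At a general point of it,
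$\e_i=1$ and $\e_j=0$ for $j\ne i$. Extend the corresponding datum by zero
maps to and from the summand $\CM$. This gives a point $y\in D_i$ which is
fixed by $\rho$, with trivial action on the fibers of the tautological
bundles $V_j$. Near $y$, the complement of $\MG^\circ(\mu)$ is the smooth
divisor $D_i$.

The bundles $\coker\sigma_i$ and $V_i$ have the same rank, because
$\langle h_i,\mu\rangle=0$. So $\det\tau_i$ is an $H$-invariant section of
\[ \LC=\det(\coker\sigma_i)^{-1}\otimes\det V_i . \]
Near $y$ it vanishes exactly along $D_i$, to some order $r\ge1$. Thus
$\LC_y$ is equivariantly isomorphic to the $r$-th power of the normal line
to $D_i$. By construction $\rho$ acts on $\LC_y$ with weight $\pm1$. Hence
it acts on the normal line with weight $\pm1$. After linearizing the circle
action near $y$, we see that a small loop around $D_i$ is an orbit of
$\rho(S^1)$.
\end{proof}

Together, Propositions~\ref{prop-full} and~\ref{prop-sc} prove
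Theorem~\ref{thm-main}(3).

\begin{remark}
For $G=SL_n$ and $\l=d\varpi_1$ with $n\ge d$, we have $X=\NC_d$ and
$H=GL_d$. The leaves are orbits with connected stabilizers, so
Proposition~\ref{prop-full} applies. Combined with Donkin's Ringel
self-duality~\cite{Don93}, this recovers the equivalence of categories
in~\cite{Mau} without the affine Grassmannian.
\end{remark}

\begin{remark}\label{rmk-klein}
If $\l$ is the highest root, then $X$ is the Kleinian singularity
$\CM^2/\Gamma$. In types $D$ and $E$ the group $H$ acts trivially on it, so
the open leaf carries all representations of $\Gamma$. When the
characteristic divides $|\Gamma|$, the leaves do not make $P_H(X;k)$ a
highest weight category.
\end{remark}

\section{Symplectic duality}\label{sec-dual}

We recall some properties of the slices from~\cite[\S2]{KWWY}. Let $K$ be a
finite-dimensional quotient of $G^\vee(\OC)$ through which it acts on
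$\overline{\Gr^\l}$. All stabilizers in $K$ are connected. Put
$\Sigma=\{\nu\in\Pi(\l):\nu\ge\mu\}$. The action map
$a:K\times\WC_\mu^\l\to\overline{\Gr^\l}$ is smooth, and its image is the
open set $U=\bigcup_{\nu\in\Sigma}\Gr^\nu$. Each $\WC_\mu^\nu$ is normal
and contracts to a point. So the leaves $\WC^\l_\mu\cap\Gr^\nu$ are
connected.

\begin{proof}[Proof of Theorem~\ref{thm-dual}]
The set $\Sigma$ is an ideal for the closure order on the leaves of $X$.
Hence $P(\overline{X_\mu};k)$ is a highest weight category. Its standard,
costandard and indecomposable tilting objects are those of $P(X;k)$ labeled
by $\Sigma$. A full tilting object is $\Psi(P_\Sigma)$, where
$P_\Sigma=\bigoplus_{\nu\in\Sigma}P(\nu)$. By
Proposition~\ref{prop-unit}, the Ringel dual of $P(\overline{X_\mu};k)$ is
the category of right $\End_G(P_\Sigma)$-modules. This is the Serre
quotient of $C_k(\l)$ by the simple modules with highest weight outside
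$\Sigma$.

Geometric Satake~\cite{MV} identifies $C_k(\l)$ with
$P_K(\overline{\Gr^\l};k)$. It takes Weyl and dual Weyl modules to the
perverse $!$- and $*$-extensions from the orbits. So the Serre quotient is
$P_K(U;k)$.

It remains to restrict to the slice. The fiber of $a$ over a point of
$\Gr^\nu$ is a bundle over $\WC^\l_\mu\cap\Gr^\nu$ whose fiber is a
stabilizer. Thus $a:K\times\WC^\l_\mu\to U$ is smooth and surjective with
connected fibers. By~\cite[4.2.5]{BBD}, the shifted functor $a^*$ is exact
and fully faithful. It commutes with $!$- and $*$-extensions from strata.
For an equivariant $\FC$ we have
$a^*\FC\cong\uk_K\boxtimes\FC|_{\WC^\l_\mu}$. Hence shifted restriction is
an equivalence $P_K(U;k)\cong P(\WC_\mu^\l;k)$, compatible with the
labeling of the leaves.
\end{proof}

\section{Stalks and decomposition numbers}\label{sec-stalks}

The passage to integer coefficients is modeled on~\cite[\S8]{MV}.

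\begin{proof}[Proof of Theorem~\ref{thm-stalks}]
Dualizing Proposition~\ref{prop-weyl}, we find that over every field the
stalks of $\JC_!(\mu)$ have the stated dimensions. In particular their
Euler characteristics do not depend on the field.

Put $\JC=\JC_!(\mu;\ZM)$ and let $\ell$ be a prime. The complex
$\FM_\ell\otimes^L\JC$ has perverse cohomology only in degrees $-1$ and
$0$. In degree $0$ it is $\JC_!(\mu;\FM_\ell)$, by right $t$-exactness. In
degree $-1$ it is the kernel of multiplication by $\ell$ on $\JC$. The
stalks of $\FM_\ell\otimes^L\JC$ have the same Euler characteristics as
those of $\QM\otimes\JC=\JC_!(\mu;\QM)$. So all stalks of this kernel have
Euler characteristic zero. A nonzero perverse sheaf has nonzero Euler
characteristic at a general point of its support. Hence the kernel
vanishes.

Thus $\JC$ is torsion-free, and $k\otimes^L\JC\cong\JC_!(\mu)$ for every
field $k$. A stalk of $\JC$ has no odd cohomology modulo any prime. So its
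cohomology is free and even, with the stated ranks.

Finally, $S_\QM(\l)$ is semisimple, so $P(X;\QM)$ is semisimple by
Theorem~\ref{thm-main}. Therefore $\JC_!(\mu;\QM)=\ic(\mu;\QM)$. The kernel
of $\JC\to\ic(\mu;\ZM)$ is then a torsion subobject of $\JC$, and so it is
zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-tilt}]
The objects $\JC_!(\mu)$ and $\JC_*(\mu)$ are Verdier dual, so they have
the same composition factors. The injective hull of $\ic(\nu)$ is
$\Psi T(\nu)$. Hence
\[
[\JC_*(\mu):\ic(\nu)]=\dim\Hom(\Psi\Delta(\mu),\Psi T(\nu))
=\dim\Hom_G(\Delta(\mu),T(\nu)),
\]
which is $(T(\nu):\Delta(\mu))$. By Theorem~\ref{thm-stalks},
$\ch\Wloc(\nu)=\sum_\mu\chi(\JC_!(\mu)_x)\ch\Delta(\mu)$. Expanding each
$\JC_!(\mu)$ into its composition factors gives the second formula.
\end{proof}

\section{Geometric Schur functors}\label{sec-schur}

We end by recovering the tilting modules of $G$ from $X$.

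\begin{prop}\label{prop-exact}
The assignment $\Phi\mapsto\Phi(\TC)$ is an equivalence from the category
of exact $k$-linear functors from $P(X;k)$ to finite-dimensional vector
spaces, to the category of tilting modules in $C_k(\l)$. The multiplicity
of $T(\mu)$ in $\Phi(\TC)$ is $\dim\Phi(\ic(\mu))$.
\end{prop}

\begin{proof}
The assignment $\mathcal I\mapsto\Hom(-,\mathcal I)^*$ is an
anti-equivalence from injective objects to exact functors. The functor
$\Psi$ is an equivalence from tilting modules to injective objects. By
Proposition~\ref{prop-unit}, $\Hom(\TC,\Psi T)^*$ is the contravariant dual
of $T$. Contravariant duality is an anti-equivalence of the category of
tilting modules which fixes each $T(\mu)$. Both claims follow.
\end{proof}

Now suppose that $\l=\varpi_{i_1}+\dots+\varpi_{i_d}$ with each term
minuscule, and put $E=\bigotimes_r\Delta(\varpi_{i_r})$. This is a tilting
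module. Choose a generic cocharacter $\rho$ of a maximal torus of $H$. Let
$X^+$ and $X^-$ be the attracting and repelling sets of $0\in X$.

\begin{thm}\label{thm-schur}
The functor $\Phi=H_c^0(X^+,-)$ is exact on $P(X;k)$. We have
$\Phi(\TC)\cong E$ and $\End(\Phi)\cong\End_G(E)$. The functor $\Phi$
exhibits the category of $\End_G(E)$-modules as a Serre quotient of
$P(X;k)$. The simple $\End_G(E)$-modules are the nonzero spaces
$H_c^0(X^+,\ic(\mu))$.
\end{thm}

\begin{proof}
By~\cite[Lemma~3.2]{Na01b}, the fixed locus of $\rho$ in $\MG(\g)$ is the
disjoint union of the products $\prod_r\MG(\g_r;\varpi_{i_r})$ with
$\sum\g_r=\g$. By (N1), each nonempty factor is a point. So there are
$\dim E_\g$ fixed points. Being isolated, they are also fixed by the
contracting action, and so they lie over $0$. The map $\pi$ is projective
and surjective, so $0$ is the only fixed point of $\rho$ in $X$.

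Since $\rho$ preserves the symplectic form, $\pi_\g^{-1}(X^\pm)$ is a union
of $\dim E_\g$ affine cells of dimension $d_\g/2$. In particular
$\dim(X^\pm\cap X_\mu)\le d_\mu/2$. For $\FC\in P(X;k)$, it follows that
$H_c^n(X^+,\FC)=0$ for $n>0$ and $H^n_{X^-}(X,\FC)=0$ for $n<0$. These two
groups are isomorphic by Braden's theorem~\cite{Bra}. So $\Phi$ is exact,
just as for the weight functors of~\cite{MV}.

The space $\Phi(\TC_\g)=H_c^{d_\g}(\pi_\g^{-1}(X^+);k)$ has dimension
$\dim E_\g$. By Proposition~\ref{prop-exact}, $\Phi(\TC)$ is a tilting
module. It has the character of $E$, so it is isomorphic to $E$. The same
proposition gives $\End(\Phi)\cong\End_G(E)$. The remaining statements hold
for any functor represented by a projective object.
\end{proof}

For $X=\NC_d$, the set $X^+$ is the nilradical of a Borel subalgebra. Then
$\Phi$ is parabolic restriction to the torus, which is represented by the
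Springer sheaf. This is the geometric Schur functor of~\cite{Mau}.

\end{document}
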